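\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{palatino}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage{amsmath,amsthm,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\title[A Sharp Alexander Theorem]{A Sharp Alexander Theorem for High Dimensional \\ Links with Cyclic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for $n\geq 3$, a closed oriented piecewise linear $n$-manifold in $S^{n+2}$ whose complement has cyclic fundamental group is isotopic to a closed braid with $n$ sheets. The number $n$ is best possible in every such dimension. We also show that an arbitrary link becomes a closed braid with $n$ sheets once suitable $1$-handles are attached.
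\end{abstract}

\maketitle

\section{Introduction}
Alexander \cite{A} proved that all oriented links in $S^3$ can be braided. The least number of strands needed is the braid index, and by Papakyriakopoulos \cite{Pa} a knot with cyclic group has braid index one. In this paper we determine what becomes of the second statement in high dimensions.

A closed oriented $n$-manifold in $S^{n+2}$, or \textit{$n$-link}, is a closed $d$-braid if it lies in the neighborhood $S^n\times D^2$ of the standard sphere and projects to $S^n$ as a $d$-fold branched covering. Following work of Rudolph \cite{R}, Viro and Kamada \cite{K1,K2} extended Alexander's theorem to $n=2$. Etnyre and Furukawa \cite{EF} asked about general $n$. Kolay \cite{Ko} settled the piecewise linear case for $n=3$, and asked whether it holds for $n>3$. His proof, like Alexander's, creates a new sheet each time a negative simplex is pushed across the axis, so the number of sheets grows with the complexity of the link.

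Small numbers of sheets are known to suffice when the embedding is not prescribed. Every closed connected oriented $3$-manifold is a $3$-fold branched cover of $S^3$, by Hilden \cite{H} and Montesinos \cite{M1}, and it has some embedding in $S^5$ as a closed $3$-braid \cite{HLM}. Piergallini \cite{Pi} obtained $4$-fold covers of $S^4$. In the other direction, Berstein and Edmonds \cite{BE} showed that the torus $T^n$ needs at least $n$ sheets.

Our main result is that $n$ sheets suffice for a prescribed embedding, in every dimension $n\geq3$, as soon as its group is cyclic.

\begin{thm}[\textbf{Sharp Alexander Theorem}]\label{1}
Let $d\geq n\geq 3$. A piecewise linear locally flat $n$-link is isotopic to a simple closed $d$-braid whose monodromy group is the whole braid group $B_d$ if and only if its group is infinite cyclic. The maximal braid index of an $n$-link with cyclic group is exactly $n$.
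\end{thm}

For example, every $3$-manifold in $S^5$ with cyclic group is a closed $3$-braid. The theorem covers all simple knots, and all links of isolated complex hypersurface singularities, of dimension $n\geq3$. Some condition on the group is necessary for a bound of this kind, because the group of a closed $d$-braid is generated by $d$ elements.

For $n=1$ the bound $n$ is the unknotting theorem quoted above. A connected surface in $S^4$ has braid index at most two exactly when it is unknotted \cite{K2}, so for $n=2$ the bound amounts to the smooth unknotting conjecture for orientable surfaces. We prove nothing about that case. Theorem~\ref{1} is the analogous statement in all higher dimensions, where there are many nontrivial knots with cyclic group.

The proof has two halves. Instead of pushing a negative region across the axis, we tube it to positive sheets that are already present, as one does for the absolute degree of a map (compare \cite{E2}). This keeps the number of sheets fixed but changes the link. It gives the following result, whose case $d=n=2$ is a theorem of Hosokawa and Kawauchi \cite{HK}.

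\begin{thm}\label{2}
Let $d\geq n\geq 2$. By an isotopy and the attachment of finitely many $1$-handles, any $n$-link can be turned into a simple closed $d$-braid with monodromy group $B_d$.
\end{thm}

When the group is cyclic, we then cancel the $1$-handles by $2$-handles that respect the braiding. This half is modeled on the extension of $3$-fold coverings over $2$-handles by Montesinos \cite{M2} and Edmonds \cite{E1}. The new difficulty is to realize the core of the handle in the complement of the link, and not just its attaching circle.

As a consequence, the theorem of Hilden, Lozano and Montesinos \cite{HLM} extends to all dimensions, for those manifolds that embed at all.

\begin{cor}\label{3}
If a closed connected oriented piecewise linear $n$-manifold, $n\geq 3$, has a locally flat embedding in $S^{n+2}$, then it embeds as a closed $n$-braid.
\end{cor}

\textit{Organization}. Section 2 fixes our conventions on closed braids. Section 3 describes cellular moves and braided handles. Theorem~\ref{2} is proved in Section 4. In Section 5 we cancel the handles, prove Theorem~\ref{1} and Corollary~\ref{3}, and close with some questions.

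\section{Closed Braids and Monodromy}
Unless we say otherwise, manifolds and embeddings are piecewise linear, submanifolds are locally flat, and isotopies are ambient. Our reference for general position and regular neighborhoods is \cite{RS}. Links are nonempty and have dimension $n\geq2$. The \textit{group} of a link $M$ is $\pi_1(S^{n+2}\setminus M)$. If it is cyclic, then by Alexander duality it is infinite and $M$ is connected. By Wall \cite{W}, a link has a neighborhood $M\times D^2$, and hence by \cite{LR} it is isotopic to a triangulation of a smooth submanifold.

Write $S^{n+2}=(S^n\times D^2)\cup(D^{n+1}\times S^1)$, identify the interior of $D^2$ with $\R^2$, and let $p:S^n\times D^2\to S^n$ be the projection. \textit{Fibered coordinates} are coordinates in which $p$ is still the projection to the first $n$ variables, and which preserve the orientation of the fibers.

Suppose that $M\subset S^n\times\R^2$ and that $p|_M$ is finite-to-one. In a triangulation making $p|_M$ simplicial, each $n$-simplex is \textit{positive} or \textit{negative} according to whether $p$ preserves its orientation. Let $\deg y$ be the local degree of $p|_M$ at $y$. The sum of the local degrees in a fiber is the \textit{degree} $d$ of $M$. We call $y$ \textit{regular} if $p|_M$ is an orientation preserving homeomorphism near $y$. A point that lies in no negative simplex is either regular or has $\deg y\geq 2$, and in the second case it is a \textit{branch point}.

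If there are no negative simplices, then $p|_M$ is a branched covering \cite[Theorem~3]{Ko} and $M$ is a \textit{closed $d$-braid}. The image $\cB\subset S^n$ of the branch points is a polyhedron of dimension at most $n-2$. Its points in open $(n-2)$-simplices are called \textit{generic}. The braid is \textit{simple} if there are $d-1$ points of $M$ over each generic point of $\cB$.

Put $\psi(a,b)=\operatorname{sign}(ab)\min(|a|,|b|)$. For any $c>0$, the map
$$(a,b)\mapsto(c|a|-|b|,\psi(a,b))$$
is an orientation preserving double branched covering of the plane. Near a branch point over a generic point, a simple braid is the product of $\R^{n-2}$ with the cone on a classical closed $2$-braid. By local flatness this $2$-braid is $\sigma_1^{\pm1}$. So in suitable fibered coordinates $(x_1,\dots,x_n,a,b)$ the braid is given by
\begin{equation}\label{model}
|a|-|b|=x_1,\qquad \psi(a,b)=x_2 .
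\end{equation}
Over the positive $x_1$-axis, the two points of $M$ are joined by a segment of the $a$-axis. We call this segment, and any arc obtained by transporting it along a path in $S^n\setminus\cB$, a \textit{vanishing arc}.

The \textit{monodromy} of a closed braid is the homomorphism $\pi_1(S^n\setminus\cB)\to B_d$ given by transporting the fiber. A \textit{lasso} is a loop that runs to a generic point of $\cB$, circles $\cB$ once, and returns the same way. Lassos generate $\pi_1(S^n\setminus\cB)$. In a simple braid, the monodromy of a lasso is a half twist about its vanishing arc. We call a closed braid \textit{full} if it is simple and its monodromy is onto.

\section{Cellular moves and handles}
Let $h\subset S^{n+2}$ be an $(n+1)$-ball that meets a link $M$ in an $n$-dimensional submanifold of $\partial h$. Suppose that $h$ can be oriented so that $h\cap M$ cancels in the sum of cycles $M+\partial h$. If $h\cap M$ is a ball, then passing to $M+\partial h$ is a \textit{cellular move}, and it is realized by an isotopy \cite[Proposition~4.15]{RS}.

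If instead $h\cong D^j\times D^{n+1-j}$ with $h\cap M=\partial D^j\times D^{n+1-j}$, we say that $M+\partial h$ is obtained by attaching a \textit{$j$-handle}. Its \textit{core} is $D^j\times 0$ and its \textit{cocore} is $0\times D^{n+1-j}$. Near either foot, attaching a $1$-handle agrees with a cellular move along half of the handle, so the result is again locally flat.

\begin{lem}\label{group}
Suppose that $M$ has cyclic group, and that $M'$ is obtained from $M$ by attaching a $1$-handle $h$ with cocore $C$. Then the complements of $M'\cup C$ and of $M'$ both have infinite cyclic fundamental group, generated by a meridian of $M'$.
\end{lem}
\begin{proof}
The polyhedron $M\cup h$ collapses to $M'\cup C$, and also to the union of $M$ with the core. The core has co-dimension at least three, so the complement of $M'\cup C$ has the same group as $M$. Since $C$ has co-dimension two, this group maps onto the group of $M'$.
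\end{proof}

Let $M$ be a simple closed braid. A \textit{matching path} is a path $\alpha$ in $S^n$ that meets $\cB$ only at its ends, which are generic, and along which the vanishing arcs coming from the two ends are isotopic. The resulting family of arcs sweeps out the \textit{matching disc} $D_\alpha$. Its boundary $\Sigma_\alpha\subset M$ consists of two lifts of $\alpha$. (The terminology comes from Lefschetz fibrations.)

\begin{lem}\label{handles}
\begin{enumerate}
\item An arc in a fiber that joins two regular points of a link, and otherwise misses it, is the core of a $1$-handle whose attachment creates no negative simplices. It creates a small $(n-2)$-sphere of branch points of degree two, with the given arc as vanishing arc.
\item If $n\geq 3$ and $\alpha$ is an embedded matching path for a full $d$-braid, then $D_\alpha$ is the core of a $2$-handle whose attachment gives another full $d$-braid.
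\end{enumerate}
\end{lem}
\begin{proof}
For $j=1,2$, take coordinates $(x',x'',\xi)\in\R^{j-1}\times\R^{n-j}\times\R$ on the base and $(a,b)$ on the fiber. Put $r_+=|a|+|x'|$ and $r_-=|b|+|x''|$, using $\ell^1$ norms. Inside the hypersurface $\psi(a,b)=\xi$, consider
$$N=\{r_+-r_-=1\},\qquad h=\{r_+-r_-\leq1,\ r_-\leq\delta(1+r_+)\},$$
where $\delta>0$ is small. Then $h$ is a $j$-handle on $N$, with core $\{r_+\leq 1,\ r_-=0\}$. The result of attaching it is given by
$$\max\big(r_+-r_--1,\ \delta(1+r_+)-r_-\big)=0,\qquad\psi(a,b)=\xi .$$
On each simplex, the Jacobian of these equations with respect to $(a,b)$ is positive. So all simplices are positive. The only branch points are at $a=b=0$, and they have degree two.

For $j=1$, the manifold $N$ consists of two regular sheets and the core is an arc in a fiber. This proves (1).

For $j=2$, we must find fibered coordinates near $D_\alpha$ in which $M$ becomes $N$. Near the two ends of $\alpha$ use \eqref{model}, with $x_1=1+|x''|-|x'|$ and $x_2=\xi$. Since $n\geq3$, we can reverse a coordinate of $x''$ at one end if necessary, so that the two charts on the base extend along $\alpha$. Over the middle of $\alpha$, use a family of disc neighborhoods of the arcs as charts on the fibers. After possibly replacing $(a,b)$ by $(-a,-b)$ at one end, these can be matched with both end charts. The new braid is simple. Its monodromy is onto because loops in the base can be pushed off $\alpha$.
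\end{proof}

\section{Braiding up to $1$-handles}
In the first subsection we put a link in a position where its negative part has controlled singularities. In the second we remove the negative part and prove Theorem~\ref{2}.

\textit{Strategy of proof}. We cut the negative part into balls, and join each ball by a $1$-handle to a positive sheet over the same region of the base. Balls that touch must use different sheets, and up to $n+1$ balls meet at a point. A general fiber with a negative point has at least $d+1$ positive points, which is why $d\geq n$ suffices. Most of the work is to preserve this count in the special fibers.

\subsection{Isotoping a link to be prepared}
\textit{Notation}. Identify the interior of a fixed ball in $S^n$ with $\R^n$. We write $x$ for points of the base and $(u,v)$ for coordinates on the fiber. If $p|_M$ is finite-to-one and $y\in M$, put
$$e(y)=\begin{cases}\deg y+1&\text{if $y$ lies in a negative simplex,}\\ \deg y&\text{if $y$ is a branch point,}\\ 0&\text{if $y$ is regular.}\end{cases}$$
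Let $e(x)$ be the sum of $e(y)$ over the points $y\in M$ above $x$. We call $M$ \textit{prepared} if the following conditions hold.
\begin{enumerate}
\item[(P1)] The union of the negative simplices is a disjoint union of compact $n$-manifolds, called \textit{floors}, each of which $p$ maps injectively into $\R^n$.
\item[(P2)] For each floor $P$ there are fibered coordinates on $\R^n\times\R^2$ and an $\epsilon>0$ with the following properties. The floor lies in $\{u=v=0\}$. The points of $M\setminus P$ over $p(P)$ with $|u|,|v|\leq2\epsilon$ are regular and satisfy $v=0$. No two of them in the same fiber lie on the same side of the origin.
\item[(P3)] For each $j\geq1$, the set $\{x:e(x)\geq j\}$ has dimension at most $n-j$.
\end{enumerate}
A prepared link without floors is a simple closed braid, by (P3) with $j=3$.

\begin{lem}\label{prepare}
Every link is isotopic to a prepared link in $\R^n\times\R^2$.
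\end{lem}
\begin{proof}
Smooth $M$ and choose a connected Seifert hypersurface for it in $\R^n\times\R^2$. This has the homotopy type of an $n$-complex, so its Gauss map to $S^{n+1}$ is null-homotopic. Gromov's directed embedding theorem \cite[Theorem~2.2.1]{EM} says that if the Gauss map of an embedded open manifold can be deformed into an open set of planes, then the embedding can be isotoped so that its tangent planes lie in that set. We may therefore take the hypersurface transverse to the $v$-direction.

After a fine triangulation, $M$ bounds a piecewise linear hypersurface on which $(x,u)$ are local coordinates. Let $V$ be its interior. Rotating the fibers by a half turn if necessary, we may assume that the boundary of a region $u\leq r(x)$ in $V$ is positive. Let $K\subset V$ be a spine of dimension at most $n$. After subdividing and perturbing $K$, each simplex lies in a chart, is linear there, and is mapped injectively by $p$. The boundary of any regular neighborhood of $K$ in $V$ is isotopic to $M$.

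We build such a neighborhood one simplex at a time, in order of increasing dimension. Suppose that $W\subset V$ is a compact $(n+1)$-manifold whose interior contains the simplices treated so far, and that:
\begin{enumerate}
\item[(a)] $W\cup K$ collapses to $K$;
\item[(b)] $\partial W$ is prepared and its floors miss $K$;
\item[(c)] near each point of $\partial W$ not on a floor, $W$ has the form $u\leq r(x)$.
\end{enumerate}
Let $\sigma$ be the next simplex and let $E$ be the closure of $V\setminus W$. Then $\sigma\cap E$ is a compact subset of the interior of $\sigma$. In a chart around $\sigma$, choose an affine function $\bar u(x)$ such that $z=u-\bar u(x)$ vanishes on $\sigma$. Let $\rho(x)$ be the distance from $x$ to $p(\sigma)$ in the maximum norm. On a simplex containing $\sigma$, the function $z$ vanishes wherever $\rho$ does. Hence there is a constant $c>0$ with $|z|\leq c\rho$ on $K$ near $\sigma\cap E$. Choose a generic $\Lambda>2c$, then a small generic $\eta>0$, and put
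$$H=E\cap\{\max(-z,\ z+\Lambda\rho)\leq\eta\},\qquad W'=W\cup H .$$

The function in this formula is nonnegative and vanishes exactly on $\sigma$. So $H$ is a derived neighborhood of $\sigma\cap E$ in $E$, for a triangulation in which $\partial W$ and $K\cap E$ are subcomplexes. It follows that $W'$ is a manifold with $\sigma$ in its interior, and that $H$ collapses to $H\cap(W\cup K)$. This gives (a) for $W'$. Also $H$ misses the old floors.

Near $\sigma\cap\partial W$, the manifold $W$ has the form $u\leq r(x)$. The new negative part of the boundary is
$$P=\{z=-\eta,\ \ \rho\leq 2\eta/\Lambda,\ \ \bar u-r\geq\eta\},$$
where the last inequality is imposed only near $\sigma\cap\partial W$. It misses $K$, because $2c\eta/\Lambda<\eta$. Condition (c) holds for $W'$, since away from the floors $W'$ is locally the region below one graph or below the maximum of two.

By genericity, the level sets $\rho=2\eta/\Lambda$ and $\bar u-r=\eta$ are transverse to each other and to the simplices of a triangulation of the base on whose open simplices $e$ is constant. Thus $P$ is a manifold, and (P1) holds. Over $p(P)$, the only points of $\partial W'\setminus P$ near $P$ lie on the graph $u=r(x)$, on one side, and on the graph $z+\Lambda\rho=\eta$, on the other. If $V$ is the graph $v=\nu(x,u)$ in our chart, then $(z+\eta,\ v-\nu(x,u))$ are fiber coordinates satisfying (P2). Finally, a point of $P$ has local degree $-1$, $0$ or $1$ according as none, one or both of the two inequalities defining $P$ are equalities. So $e$ increases by one along each of the two level sets, and transversality gives (P3).

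At the end, $W$ is a manifold neighborhood of $K$ that collapses to $K$, so it is a regular neighborhood.
\end{proof}

\subsection{Removing the floors}
A coloring of the vertices of a complex is \textit{proper} if the two ends of each edge have different colors. The next lemma is known (see \cite[Theorem~3.1]{IKN}), and we include a short proof.

\begin{lem}\label{color}
Let $L$ be a complex of dimension less than $m$, properly colored from a set of at least $m+1$ colors. Then the coloring extends properly to a subdivision of the cone on $L$ that is unchanged on $L$.
\end{lem}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Give the apex $a$ some color $0$. The improperly colored edges are the edges $ab$ where $b\in L$ has color $0$, and no two of them lie in a common simplex. The star of such an edge is the join of $\{a,b\}$ with the cone on the link of $b$ in $L$, whose apex is the midpoint of $ab$. This link has dimension less than $m-1$ and does not use the color $0$. Apply the inductive hypothesis to it, using the other colors.
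\end{proof}

\begin{prop}\label{floor}
Let $M$ be a prepared link of degree $d\geq n$, and let $P$ be a floor. By attaching $1$-handles over a neighborhood of $p(P)$, we can obtain a prepared link of degree $d$ whose floors are the other floors of $M$.
\end{prop}
\begin{proof}
Use the coordinates of (P2), and identify $P$ with $p(P)$. Let $\cT$ be a triangulation of $P$ over which $p|_M$ is simplicial. Let $x$ lie in an open simplex $\tau$ of $\cT$, and suppose that the fiber over $x$ has $f$ regular points and $g\geq1$ points on floors. Summing local degrees gives $d=f+e(x)-g$. By (P3) we have $e(x)\leq n-\dim\tau$, so
\begin{equation}\label{count}
f\geq\dim\tau+1 .
\end{equation}

\textit{Visible points}. Let $\Theta$ be the boundary of the square $|u|,|v|\leq\epsilon$, and identify the closed exterior of the square with $\Theta\times[0,\infty)$. The \textit{ray} of $\theta\in\Theta$ is the segment from the origin to $\theta$, followed by $\theta\times[0,\infty)$. Each point $y\in M\setminus P$ over $P$ lies on one ray $\theta(y)$. Inside the square, these points lie on the two \textit{horizontal} rays, which start along $v=0$.

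A regular point $y$ over $x\in P$ is \textit{visible} if no point of $M$ lies strictly between the origin and $y$ on its ray, and the origin of the fiber over $x$ is not a limit of points of $M\setminus P$ lying over $P$ on the rays $\theta(y)$ of nearby fibers. The second requirement concerns only horizontal rays. Visibility is an open condition, and by (P2) all points of $M\setminus P$ in the square are visible.

\textit{General Position}. We claim that, after perturbing the coordinate $\theta$ outside the square, the points of $\tau$ over which at least $k$ regular points are invisible form a set of dimension at most $\dim\tau-k$, for all $\tau$ and $k$.

Triangulate $P\times\Theta\times[0,\infty)$ so that $M$ meets it in a subcomplex and $p$ is simplicial. It suffices to prove the claim over the open simplices of the resulting subdivision of $\cT$. In a derived subdivision compatible with $p$, move the barycenter of each open simplex $\sigma$ of $M$ outside the square by a small amount $t_\sigma$ in the $\theta$-direction. This is a fibered change of coordinates. The parameter $t_\sigma$ changes $\theta$ at a nonzero rate at every point of $\sigma$, and does not affect the other open simplices over $p(\sigma)$.

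An invisible regular point $y$ lies outside the square. Either $\theta(y)$ is horizontal, or $\theta(y)=\theta(y')$, where $y'$ is the first point of $M\setminus P$ on the ray and is not an invisible regular point. So $k$ invisible points give $k$ equations, each containing a parameter that occurs in none of the others. The claim follows from Sard's theorem.

Now subdivide $\cT$ so that visibility is constant on each open simplex of $M$ over it. By \eqref{count} and the claim, the set $F(\tau)$ of visible sheets over an open simplex $\tau$ has at least $\dim\tau+1$ elements. If $\tau$ is a face of $\tau'$, then continuation of sheets defines an injection $F(\tau)\to F(\tau')$.

\textit{Choosing the sheets}. Apply Lemma~\ref{color} to the simplices of $\cT$ in order of increasing dimension, with $F(\tau)$ as the set of colors on $\tau$. We get a subdivision $\cT'$ and a visible point over each of its vertices, such that the points over adjacent vertices continue to different sheets. Let $Q_i\subset P$ be the dual cell of the vertex $i$ in $\cT'$, which is an $n$-ball. The point chosen over $i$ continues to a section $y_i$ of visible points over $Q_i$. On $Q_i\cap Q_j$ the sections $y_i$ and $y_j$ are everywhere different, so they lie on different rays.

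Extend $y_i$ to a section of regular points over a neighborhood of $Q_i$ in $\R^n$. Let $\phi_i(x,t)$, for $0\leq t\leq1$, parametrize the part of the ray from the origin to $y_i(x)$. The straight segments inside the square do not vary piecewise linearly with $x$, so we replace them by a fine piecewise linear approximation, which changes their directions arbitrarily little. By visibility, the tube $\phi_i(Q_i\times[0,1])$ meets $M$ only in $Q_i$ and $y_i(Q_i)$. Two different tubes meet only in $Q_i\cap Q_j\subset P$.

\textit{Attaching the handles}. Enlarge $Q_i$ by an outer collar in $\R^n$. Let $\rho_i$ be zero on $Q_i$ and equal to the collar coordinate outside it. For small $\delta>0$, put
$$h_i=\{\phi_i(x,t):\rho_i(x)\leq\delta t\}.$$
This is a ball, bounded by $Q_i$, a ball in the sheet $y_i$, and a side that projects injectively to the collar.

For compact polyhedra $A$ and $A'$, the distance from a point of $A$ to $A'$ is at least a constant times its distance to $A\cap A'$. Hence, for $x\in Q_i$ and $t\leq1/2$, the point $\phi_i(x,t)$ is at distance at least $ct$ from $M$ and from the other tubes, for some $c>0$. A point of $h_i$ with parameter $t$ is within $O(\delta t)$ of a point of the $i$th tube with the same parameter. Using this for $t\leq1/2$ and compactness for $t\geq1/2$, we see that for small $\delta$ the ball $h_i$ meets $M$ only in its two ends, and $h_i\cap h_j=Q_i\cap Q_j$. So the $h_i$ can be attached one after another as $1$-handles.

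Orient $h_i$ so that in $\partial h_i$ the end in the sheet $y_i$ is negative, while $Q_i$ and the side are positive. In $M'=M+\sum\partial h_i$, the floor $P$ has been canceled and all new simplices are positive. The degree is unchanged, and so is a neighborhood of each of the other floors. Thus (P1) and (P2) hold.

The new points of $M'$ off $P$ are regular. If a point $y\in P$ lies in exactly $j+1$ of the cells $Q_i$, then its local degree increases by $j+1$, and it no longer lies on a floor. So $e(y)$ increases by at most $j$. The points lying in at least $j+1$ dual cells have co-dimension at least $j$ in every simplex of $\cT$. Hence (P3) still holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{2}]
By Lemma~\ref{prepare} we may assume that $M$ is prepared and lies in $\R^n\times\{u<0\}$. It has degree zero. Add the spheres $S^n\times\{(i,0)\}$ for $1\leq i\leq d$. Use Lemma~\ref{handles}(1) to join a regular point of $M$ to the first sphere along an arc in $\{u\leq1\}$, over a point near which $e=0$. In the same way join consecutive spheres along straight segments, over $d-1$ distinct points outside the closure of $\R^n$.

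These are Markov stabilizations. The last sphere bounds a ball that meets the rest only in the foot of its handle, so sphere and handle can be removed by two cellular moves, and so on. The new link is therefore isotopic to $M$. It is prepared and has degree $d$.

Applying Proposition~\ref{floor} to each floor gives a simple closed $d$-braid. Nothing changes outside $\R^n$, where the monodromy already contains $\sigma_1,\dots,\sigma_{d-1}$.
\end{proof}

\section{Removing the $1$-handles}
In the first subsection we show that a full braid has as many matching discs as homotopy theory allows. In the second we use them to prove Theorem~\ref{1}. Throughout this section $n\geq3$ and $d\geq3$.

\subsection{Realizing discs by matching paths}
Let $M$ be a full $d$-braid with complement $X$. A \textit{disc on $M$} is a continuous map $D^2\to S^{n+2}$ for which the preimage of $M$ is $\partial D^2$. Homotopies of such discs are through discs on $M$.

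\begin{prop}\label{match}
Every disc on $M$ is homotopic to the matching disc of an embedded matching path.
\end{prop}

\textit{Notation}. Fix a base point in $S^n\setminus\cB$, let $F$ be the complement of $M$ in the fiber $D^2$ over it, and put $\Gamma=\pi_1(S^n\setminus\cB)$. Fix $\infty\in\partial D^2$ and put $S=S^n\times\infty$. Since $S$ is $2$-connected, we may treat it as a base point of $X$.

All half twists are conjugate and the monodromy is onto, so there are lassos with monodromies $\sigma_1^{\pm1},\dots,\sigma_{d-1}^{\pm1}$. Thicken them to a $2$-disc $\Delta\subset S^n$ meeting $\cB$ transversely in $d-1$ points. The part of $M$ over $\Delta$ is an unknotted disc in $\Delta\times D^2$, so its complement $E_\Delta$ is homotopy equivalent to a circle. The image $\Gamma_0$ of $\pi_1(\Delta\setminus\cB)$ in $\Gamma$ maps onto $B_d$. For each lasso $s$, choose $g_s\in s\Gamma_0$ with trivial monodromy. Then $\Gamma$ is generated by $\Gamma_0$ and the $g_s$.

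A \textit{tail} is an embedded arc in the base fiber that runs from a point of $M$ to $\infty$ and otherwise misses $M$. For a tail $\gamma$, let $\mu_\gamma$ be the loop that runs back along $\gamma$, goes around $M$, and returns to $\infty$. We call $\gamma$ \textit{adapted} to a lasso $s$ if it is disjoint from the vanishing arc of $s$, except perhaps at its starting point. For each $s$ there are $d$ adapted tails meeting only at $\infty$, and their loops form a basis of $\pi_1(F)$. Transporting $\mu_\gamma$ around $g_s$ gives a loop of loops in $X$, and hence a class $\Omega(\gamma,s)\in\pi_2(X)$.

\begin{lem}\label{pi2}
The group $\pi_1(X)$ is infinite cyclic, and $\pi_2(X)$ is generated as a $\pi_1(X)$-module by the classes $\Omega(\gamma,s)$ with $\gamma$ adapted to $s$.
\end{lem}
\begin{proof}
The space $X$ is obtained from $E=(S^n\times D^2)\setminus M$ by attaching cells of dimension at least four. Let $E^\circ$ be the part of $E$ over $S^n\setminus\cB$, which is a bundle with fiber $F$. A generic map of a $2$-complex into $E$ meets $p^{-1}(\cB)$ in finitely many points. Each of these can be slid within its fiber to $S$, together with a small disc transverse to $p^{-1}(\cB)$. So the pair $(E,E^\circ\cup S)$ is $2$-connected.

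Let $Y$ be the wedge of $\Delta\setminus\cB$ with one circle for each $g_s$. The map $Y\to S^n\setminus\cB$ is onto on $\pi_1$, so up to homotopy the target is obtained from $Y$ by attaching cells of dimension at least two. The fiber $F$ is homotopy equivalent to a wedge of circles based on $S$. Hence $E^\circ\cup S$ is obtained from the union of $S$ with the bundle over $Y$ by attaching cells of dimension at least three.

Let $Z$ be the union of $E_\Delta$, $S$, and the bundles $S^1\times F$ over the circles $g_s$. We have shown that $Z\to X$ is onto on $\pi_1$ and $\pi_2$. Up to homotopy, $Z$ is obtained from $E_\Delta\cup S\simeq S^1\vee S^n$ by attaching $2$-cells along the commutators of $g_s$ with the basis loops $\mu_\gamma$. These commutators are null-homotopic, since $g_s$ is null-homotopic in $S$. So $Z$ is a wedge of $S^1$, $S^n$ and $2$-spheres representing the classes $\Omega(\gamma,s)$. As $H_1(X)$ is infinite, the lemma follows.
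\end{proof}

Let $\cP$ be the space of paths from $M$ to $S$ that meet $M$ only at their starting point. Using the neighborhood $M\times D^2$, we identify $\cP$ up to weak equivalence with the homotopy fiber of $M\times S^1\to X$. So $\cP$ is connected, and for $\Pi=\pi_1(\cP)$ there is an exact sequence
\begin{equation}\label{exact}
\pi_2(X)\to\Pi\to\pi_1(M)\to1 .
\end{equation}
The subspace $\cP_0$ of paths lying over $\Delta$ is weakly contractible, and we use it as the base point of $\cP$. Transporting a tail $\gamma$ around $g\in\Gamma$ gives a tail $\gamma g$ and a class $[\gamma,g]\in\Pi$. These satisfy
\begin{equation}\label{cocycle}
[\gamma,gg']=[\gamma,g]\,[\gamma g,g'],\qquad [\gamma,w]=1\ \text{ for }w\in\Gamma_0 .
\end{equation}
In particular $[\gamma,g_s]=[\gamma,s]$. If $\gamma$ is adapted to $s$ and does not start on the vanishing arc, then its transport extends over the disc bounded by the lasso, and so $[\gamma,s]=1$.

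\begin{lem}\label{generate}
The group $\Pi$ is generated by the classes $[\gamma,s]$ with $\gamma$ adapted to $s$.
\end{lem}
\begin{proof}
Let $\Pi'$ be the subgroup that they generate. Any loop in $M$ can be pushed off $p^{-1}(\cB)$, and is then a product of lifts of lassos. Each such lift is traced by the starting point of an adapted tail. Hence $\Pi'$ maps onto $\pi_1(M)$.

Appending a loop $\mu_\gamma$ to the end of each path defines an automorphism $T$ of $\Pi$. It does not depend on $\gamma$, because all these loops are homotopic in $E_\Delta$. We claim that $\Pi'$ is invariant under $T^{\pm1}$. Let $\gamma$ be adapted to $s$ and start on its vanishing arc. Since $d\geq3$, there is an adapted tail $\gamma'$, disjoint from $\gamma$, that starts at a point not on the vanishing arc. We can choose $\gamma'$ to arrive at $\infty$ on either side of $\gamma$. Sliding $\gamma$ across $\gamma'$ gives an adapted tail $\gamma''$ homotopic to $\gamma\mu_{\gamma'}^{\pm1}$, where the sign depends on the side. Since $[\gamma',g_s]=1$, the transport of $\mu_{\gamma'}$ around $g_s$ is homotopic to a constant family. Thus $[\gamma'',s]=T^{\pm1}[\gamma,s]$, which proves the claim.

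Now let $\gamma$ be any tail adapted to $s$, and let $\gamma_r$ and $\mu_r$, for $r\in S^1$, be the transports of $\gamma$ and $\mu_\gamma$ around $g_s$. The loop $r\mapsto\gamma_r\mu_r$ in $\cP$ is homotopic to $r\mapsto\gamma_r$, by canceling $\gamma_r$ against its reverse and unwinding the turn around $M$. It is also homotopic to the product of the loops $r\mapsto\gamma_r\mu_0$ and $r\mapsto\gamma_0\mu_r$. The first of these represents $T[\gamma,s]$, and the second represents the image of $\Omega(\gamma,s)$ in $\Pi$. So this image lies in $\Pi'$. The images of the translates of $\Omega(\gamma,s)$ by $\pi_1(X)$ are obtained by applying powers of $T$. By Lemma~\ref{pi2}, $\Pi'$ contains the image of $\pi_2(X)$, and \eqref{exact} gives $\Pi'=\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{match}]
Let $\gamma,\gamma'$ be tails that meet only at $\infty$, with $\gamma'$ arriving to the right of $\gamma$. By \eqref{cocycle}, the set
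$$H=\{[\gamma,g]:\ g\text{ has trivial monodromy and }[\gamma',g]=1\}$$
is a subgroup of $\Pi$. The group $\Gamma_0$ maps onto $B_d$, so it acts transitively on isotopy classes of such pairs. Also $[\gamma w,w^{-1}gw]=[\gamma,g]$ for $w\in\Gamma_0$. Hence $H$ does not depend on the pair.

Consider a nontrivial generator $[\gamma,s]$ from Lemma~\ref{generate}. Since $d\geq3$, we can choose $\gamma'$ adapted to $s$ and starting off the vanishing arc. Taking $g=g_s$ shows that $[\gamma,s]\in H$. Therefore $H=\Pi$.

A loop in $\cP$ sweeps out an annulus, and capping it off in $S$ gives a disc on $M$. Every disc on $M$ arises in this way up to homotopy: move its center to $S$ and take its radii. Let our disc correspond to $\kappa\in\Pi$.

Choose a path $\lambda$ in $\Delta$ from the base point to a point of $\cB$. Choose tails $\gamma,\gamma'$ as above that, together with the vanishing arc of $\lambda$, bound a triangle with no other point of $M$ in it. Since $H=\Pi$, there is a $g$ with trivial monodromy such that $[\gamma,g]=\kappa$ and $[\gamma',g]=1$. Then $\alpha=\lambda^{-1}g\lambda$ is a matching path.

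Along $\alpha$, push the vanishing arc across the transported triangle onto the two tails. At the ends of $\alpha$ the two tails coincide. This shows that $D_\alpha$ is homotopic to the disc that corresponds to $[\gamma,g][\gamma',g]^{-1}=\kappa$. Since $n\geq3$, a small perturbation makes $\alpha$ embedded.
\end{proof}

We also need to control the isotopy class of the boundary. For $n=3$ we use the third sheet to change crossings, as in \cite{M2}.

\begin{lem}\label{isotopy}
Let $D$ be a disc on $M$ whose boundary is embedded. Then there are an embedded matching path $\alpha$ and a homotopy from $D_\alpha$ to $D$ that restricts to an isotopy on the boundary.
\end{lem}
\begin{proof}
Start with the homotopy given by Proposition~\ref{match}. Any deformation of its restriction to the boundary extends to a deformation of the whole homotopy. For $n\geq4$, the lemma follows by general position in $M$.

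For $n=3$, we may assume that the boundary moves by isotopies and finitely many crossing changes. We show how to eliminate the first crossing change. It can be performed at the start, by pushing a finger of $\Sigma_\alpha$ along a band $\tilde\beta\subset M$ and through $\Sigma_\alpha$ at the far end. By general position, $\beta=p(\tilde\beta)$ is an embedded band that misses $\cB$ and meets $\alpha$ only at its ends. Push a finger of $\alpha$ along $\beta$ and through $\alpha$. This is a homotopy through matching paths, so it carries the matching disc along.

In $M$ two fingers move, one along $\tilde\beta$ and one along the lift $\tilde\beta'$ of $\beta$ that starts on the other strand of $\Sigma_\alpha$. If $\tilde\beta'$ ends off $\Sigma_\alpha$, then the second finger moves by an isotopy, and we have realized exactly the required crossing change.

If $\tilde\beta'$ ends on $\Sigma_\alpha$, we first insert a lasso into $\beta$, near its far end. We choose one whose permutation fixes the sheet of $\tilde\beta$ and exchanges the sheet of $\tilde\beta'$ with a third sheet. Such a lasso exists because $M$ is full and $d\geq3$. The thin disc that it bounds lifts homeomorphically to the sheet of $\tilde\beta$, so $\tilde\beta$ changes only by an isotopy in the complement of $\Sigma_\alpha$. Now $\tilde\beta'$ ends off $\Sigma_\alpha$. The lemma follows by induction on the number of crossing changes.
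\end{proof}

\subsection{Isotoping a link with cyclic group to be a closed braid}
\begin{prop}\label{cancel}
Suppose that $M_0$ has cyclic group, and that $M$ is obtained from $M_0$ by attaching a $1$-handle $h$. If $M$ is isotopic to a full $d$-braid, then so is $M_0$.
\end{prop}
\begin{proof}
We may assume that $M$ is a full braid. Let $C$ be the cocore of $h$. Since $M_0$ is connected, there is a circle $\Sigma\subset M$ that meets $\partial C$ transversely in one point. Push it off $M$, away from $C$. By Lemma~\ref{group}, after twisting the push-off around $M$ it is null-homotopic in the complement of $M\cup C$. So $\Sigma$ bounds a disc $D$ on $M$ whose interior misses $C$.

Choose $\alpha$ as in Lemma~\ref{isotopy}. Let $k$ be the $2$-handle with core $D_\alpha$ given by Lemma~\ref{handles}(2), so that $M+\partial k$ is a full $d$-braid. We will show that $M+\partial k$ is isotopic to $M_0$. For this we are free to move $k$ by isotopies that preserve $M$, and to make it thinner.

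Extend the isotopy of the boundary to an isotopy of the pair $(S^{n+2},M)$, and then rotate the normal discs of $M$. This carries $D_\alpha$ to an embedded disc $D'$ that agrees with $D$ near $\Sigma$ and is homotopic to $D$, in the exterior of $M$, relative to the boundary. The intersection number of $D'$ with $C$ in $\Z[\pi_1(X)]$ is therefore zero. The Whitney trick applies to a $2$-disc and an $n$-disc in dimension $n+2\geq5$, provided that $\pi_1(X\setminus C)\to\pi_1(X)$ is injective (\cite[Theorem~6.6]{Mi}, \cite[Chapter~5]{RS}). This holds by Lemma~\ref{group}. So we may assume that the interior of $D'$ misses $C$.

Replace $h$ by a thin slice around $C$, which changes $M_0$ by two cellular moves. Make $k$ thin as well. Then $k\cap h$ is a strip in $\partial h$ joining the two feet of $h$, and $k\cap M_0$ is a ball. Thus $h$ meets $M+\partial k=M_0+\partial h+\partial k$ in a ball, and a cellular move along $h$ gives $M_0+\partial k$. A cellular move along $k$ then gives $M_0$.
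\end{proof}

\begin{proof}[Proof of Theorem~\ref{1}]
A full braid has infinite cyclic group by Lemma~\ref{pi2}. Conversely, suppose that $M$ has cyclic group. By Theorem~\ref{2} there are links $M_0,\dots,M_m$, each obtained from the previous one by attaching a $1$-handle, such that $M_0$ is isotopic to $M$ and $M_m$ is a full $d$-braid. They all have cyclic group by Lemma~\ref{group}. Applying Proposition~\ref{cancel} $m$ times shows that $M$ is isotopic to a full $d$-braid.

Taking $d=n$, we see that the braid index is at most $n$. For sharpness, embed $T^n$ in the equator $S^{n+1}\subset S^{n+2}$. Its complement is the union of two contractible pieces glued along a set with two components, so its group is infinite cyclic. By \cite{BE}, the degree of a branched covering of $S^n$ is at least the rational cup length of the covering manifold. For $T^n$ this is $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{3}]
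By Theorem~\ref{1} it suffices to find an embedding with cyclic group. We use surgery as in Kervaire \cite{Ke}. Smooth $M$, and let $\mu_0,\dots,\mu_r$ be meridians that generate its group. Do spin surgery on circles in the complement representing $\mu_i\mu_0^{-1}$. This gives $M\subset N=\#^r(S^2\times S^n)$, with complement $X$ satisfying $\pi_1(X)=\Z$.

The meridian has infinite order in $H_1(X)$, so $H_2(X)\to H_2(N)$ is onto. Since $H_2(\Z)=0$, every class in $H_2(X)$ is spherical. So a basis of $H_2(N)$ is represented by disjoint embedded $2$-spheres in $X$. Their normal bundles are trivial because $N$ is spin. Surgery on them does not change $\pi_1(X)$, and it turns $N$ into a homotopy sphere. As $n+2\geq5$, this is piecewise linearly homeomorphic to $S^{n+2}$.
\end{proof}

\subsection{Questions}
The branch sets that we construct are polyhedra, and in general they are not submanifolds.
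\begin{question}
Does Theorem~\ref{1} hold smoothly, with the branch points forming a submanifold, if one allows a larger bound depending only on $n$?
\end{question}
Our example attaining the bound is a torus, and the cup length argument says nothing about spheres.
\begin{question}
What is the largest braid index of a knotted $n$-sphere with cyclic group? Is the braid index bounded among the knotted $n$-spheres with any one fixed group?
\end{question}
Finally, the flexibility of full braids suggests a Markov theorem without stabilization.
\begin{question}
For $d>n\geq3$, are isotopic full $d$-braids always isotopic through closed $d$-braids?
\end{question}

\end{document}
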